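\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\PGL}{{\mathrm{PGL}}}
\newcommand{\SO}{{\mathrm{SO}}}
\newcommand{\Spin}{{\mathrm{Spin}}}
\newcommand{\Hsp}{{\mathrm{HSpin}}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\Invd}{{\mathrm{Inv}^3(G)_{\mathrm{dec}}}}
\newcommand{\Invi}{{\mathrm{Inv}^3(G)_{\mathrm{ind}}}}
\newcommand{\Invn}{{\mathrm{Inv}^3(G)_{\mathrm{norm}}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
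\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Degree 3 Invariants of Semisimple Groups]{Degree 3 Cohomological Invariants of Groups That Need Not Be Split or Simple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Using an exact sequence of Merkurjev, Bermudez and Ruozzi computed the degree 3 invariants of split simple groups that are neither simply connected nor adjoint. We determine the group of normalized degree 3 invariants of every semisimple group of inner type over every field. For all semisimple groups, including those of outer type, we compute the lattice $\Dec(G)$ and show that $\CH^2(BG)$ is torsion free. As an application, we prove that the degree 3 unramified cohomology of $BG$ is trivial for every split reductive group $G$, with no restriction on the Dynkin type or the field.
\end{abstract}
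\maketitle

\section{Introduction}

Let $G$ be a linear algebraic group over a field $F$. A degree 3 invariant of $G$ attaches to each $G$-torsor over an extension $K/F$ a class in
\[H^3(K):=H^3(K,\Q/\Z(2)),\]
compatibly with field extensions. In characteristic $p$, the $p$-part of the coefficients is the usual one built from logarithmic de Rham--Witt sheaves. The invariants that vanish on the trivial torsor form the group $\Invn$ of \emph{normalized} invariants.

Rost computed this group for simply connected groups \cite{GMS}. Merkurjev \cite{M1} placed it in an exact sequence for every semisimple group and treated adjoint groups of inner type. Bermudez and Ruozzi \cite{BR} treated the split groups $\SL_n/\mu_{p^r}$ and $\Hsp_{4n}$. Later computations concern mainly split groups whose simple factors have the same Dynkin type, and often only the subgroup of reductive invariants \cite{BDZ, MA, Ba1, Ba2}. These results describe the invariants modulo the decomposable ones. The resulting extension was known to split in particular cases, for instance for half-spin groups \cite{BR, Ru}.

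In this paper we allow any number of factors of any types, any center, any inner twist and any field. For every semisimple $G$ of inner type we prove (Theorem \ref{thm:main})
\[\Invn\simeq(\hat C\otimes F^\times)\oplus Q_0(G)/\Dec(G),\]
where $C$ is the kernel of the universal cover, and both lattices on the right are given in closed form in terms of the root datum and the Tits algebras. The main point is that $\Dec(G)$ is generated by elements involving one factor, listed in Theorem \ref{thm:simple}, and by one family of elements involving two factors (Theorem \ref{thm:semisimple}). This description, and the vanishing of $\CH^2(BG)_{\mathrm{tors}}$ (Theorem \ref{thm:dec}), hold for outer types as well. For outer types we fall short of a complete answer: we evaluate the last map $\theta_G^*$ of Merkurjev's sequence only for absolutely simple adjoint groups, and we do not decide whether the extension splits.

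We then prove that $H^3_{\mathrm{nr}}(F(BG))=H^3(F)$ for every split reductive group over every field (Theorem \ref{thm:nr}). Over algebraically closed fields of characteristic $0$, this was known for $\PGL_n$ \cite{Sa}, for simply connected groups \cite{M0,Ga}, for simple groups and at all odd primes \cite{M3}, for adjoint groups \cite{M4}, for groups all of whose factors have one classical type \cite{MA,Ba1}, and for exceptional types and products of copies of $D_6\times A_1$ \cite{Ba2}. As far as we know, the 2-primary part for general mixed types was open.

\section{Decomposable Invariants}

Let $G$ be semisimple, with universal cover $\tilde G$, kernel $C$ and Weyl group $W$. Let $\Lambda_r\subset\Lambda\subset\Lambda_w$ be its root, character and weight lattices, with the $*$-action of $\Gamma=\Gal(F_\sep/F)$. Let $Y_r\subset Y\subset Y_w$ be its coroot, cocharacter and coweight lattices. Then $\hat C=\Lambda_w/\Lambda$ is dual to $\pi=Y/Y_r$. We use flat cohomology and write $\partial:H^1(K,G)\to H^2(K,C)$ for the connecting map.

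Merkurjev's exact sequence \cite[Thm.~3.9]{M1}, \cite{M2} is
\begin{align}
0\to \CH^2(BG)_{\mathrm{tors}}&\to H^1(F,\hat{C}(1))\xrightarrow{\ \sigma\ }\Invn \label{eq:mes}\\
&\to Q(G)/\Dec(G)\xrightarrow{\ \theta_G^*\ } H^2(F,\hat{C}(1)). \nonumber
\end{align}
It is functorial in $G$ and $F$, the map $\theta_G^*$ is zero for split $G$, and $\sigma(x)(E)=x\cup\partial E$. The image of $\sigma$ is the group $\Invd$ of \emph{decomposable} invariants. The group $H^1(F,\hat C(1))$ classifies commutative extensions of $\pi$ by $\Gm$, or equivalently torsors under the Cartier dual of $\pi$. For inner types it is $\hat C\otimes F^\times$. Universal signs in cup products will be ignored.

\begin{thm}\label{thm:dec}
For every semisimple group $G$ the map $\sigma$ is injective, so $\CH^2(BG)$ is torsion free. If $G$ is of inner type, then $\Invd\simeq\hat C\otimes F^\times$ is a direct summand of $\Invn$.
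\end{thm}
\begin{proof}
Combine Propositions \ref{prop:inj} and \ref{prop:split} below.
\end{proof}

\subsection{Some torsors}\label{sec:torsors}
A class in $H^3(k(t))$ that is killed by $k_\sep(t)$ has a \emph{residue} in $\Br(k)$ at $t=0$. In every characteristic the residue is additive, commutes with separable extensions of $k$, vanishes on classes unramified at $t=0$, and sends $b\cup(t)$ to $b$; see \cite[Part 2, App.~A]{GMS} and \cite{Ka}.

Suppose that $G$ is quasi-split over $k$, and let $z_\gamma=(y_\gamma,w_\gamma)$ be a Galois cocycle with values in $Y\rtimes W$. By a theorem of Gille \cite{Gi} and Raghunathan \cite{Ra}, every cocycle in $W$ is the type of a maximal torus. That is, $G$ has a maximal $k$-torus $S$ whose cocharacter lattice is $Y$ with the action $\gamma\cdot v=w_\gamma(\gamma v)$. Then $y$ is a cocycle in this lattice, and $\gamma\mapsto y_\gamma(t)$ defines a class $E_z\in H^1(k(t),S)$, which we also view as a $G$-torsor.

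Let $a\in H^1(k,\pi)$ be the image of $z$, and let $\tilde S\subset\tilde G$ be the preimage of $S$. The isogeny $\tilde S\to S$ is obtained by tensoring $Y_r\subset Y$ with $\Gm$, so
\begin{equation}\label{eq:dE}
\partial E_z=a\cup(t).
\end{equation}
The stabilizer $\Omega\subset Y\rtimes W$ of the fundamental alcove maps isomorphically and equivariantly onto $\pi$. Hence every cocycle $a$ in $\pi$ lifts to a cocycle $z$ in $\Omega$, and we write $E_a$ for $E_z$. If $a$ is trivial on $\Gal(k_\sep/L)$, then $E_a$ is trivial over $L(t)$.

The next lemma is standard; compare \cite[\S2]{BM}.

\begin{lem}\label{lem:generic}
Let $1\to\Gm\to H'\to H\to1$ be a nonsplit central extension of smooth affine $k$-groups. Then some $H$-torsor over a regular extension $k_1/k$ has nonzero image in $\Br(k_1)$.
\end{lem}
\begin{proof}
Choose a representation of $H$ and an open subset $U$, with complement of codimension at least 2, such that $U\to U/H$ is a torsor. Put $k_1=k(U/H)$. The group $\Br(U/H)$ injects into $\Br(k_1)$. So if the generic torsor has zero image, then $U$ lifts to an $H'$-torsor $U'$ over $U/H$. Since $\mathrm{Pic}(U)=0$, we have $U'=U\times\Gm$, and $h\in H'$ acts by $(u,c)\mapsto(hu,f(h,u)c)$. The unit $f$ on $H'\times U$ does not depend on $u$. It is therefore a character of $H'$ that splits the extension, a contradiction.
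\end{proof}

\subsection{Injectivity and splitting}
Let $X$ be the variety of Borel subgroups of $G$.

\begin{prop}\label{prop:inj}
If $x\ne0$, then $\sigma(x)$ takes a value with nonzero residue.
\end{prop}
\begin{proof}
As $F$ is algebraically closed in $F(X)$, a nontrivial torsor under a finite group scheme stays nontrivial over $F(X)$. So we may assume that $G$ is quasi-split. Lemma \ref{lem:generic}, applied to the extension $x$, gives a field $k$ and $a\in H^1(k,\pi)$ with $x\cup a\neq0$ in $\Br(k)$. By (\ref{eq:dE}), this is the residue of $\sigma(x)(E_a)$.
\end{proof}

\begin{prop}\label{prop:split}
If $G$ is of inner type, then $\sigma$ has a left inverse.
\end{prop}
\begin{proof}
The group $F(X)^\times/F^\times$ embeds in $\mathrm{Div}(X)$, so it is free, and $F^\times$ is a direct summand of $F(X)^\times$. A left inverse over $F(X)$ thus gives one over $F$, and we may assume that $G$ is split. The extension of $Q(G)/\Dec(G)$ by $\hat C\otimes F^\times$ is then a pushout of the one over the prime field. So let $F$ be $\Q$ or $\mathbb F_p$.

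Write $\pi=\bigoplus_s(\Z/m_s)g_s$, so that $\hat C\otimes F^\times=\bigoplus_sF^\times/F^{\times m_s}$. This is a direct sum of cyclic groups; for $F=\Q$ we use $\Q^\times=\{\pm1\}\times\bigoplus_p\Z$. Since $Q(G)/\Dec(G)$ is finite, its Ext functor commutes with direct sums. It is therefore enough to extend the projection onto each cyclic summand to $\Invn$.

Let $k\supset F$, and let $a:\Gal(k_\sep/k)\to\langle g_s\rangle$ be a homomorphism cutting out an extension $L/k$. Sending $I$ to the residue of $I(E_a)$ is a homomorphism $\Invn\to\Br(L/k)$. It takes $\sigma(\chi\otimes c)$ to $\chi(a)\cup(c)$. By local class field theory, the following choices identify $\Br(L/k)$ with the desired summand and this map with the projection:
\begin{itemize}
\item for the valuation at $p$ on $\Q^\times$, take $k=\Q_p$ and $a$ unramified, sending Frobenius to $g_s$;
\item for the sign on $\Q^\times$, with $m_s$ even, take $k=\mathbb R$ and $a\neq0$;
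\item for $F=\mathbb F_p$, take $k=\mathbb F_p((u))$ and $L=k(u^{1/d})$, where $d=\gcd(m_s,p-1)$.\qedhere
\end{itemize}
\end{proof}

\section{Indecomposable Invariants}

Put $\Invi=\Invn/\Invd$. The \emph{class} of an invariant is its image in $Q(G)/\Dec(G)$. We recall these two lattices.

By a \emph{component} we mean an irreducible component of the root system over $F_\sep$. For a component $i$, let $q_i$ be the $W$-invariant quadratic form that equals $1$ on the short coroots of $i$ and vanishes on the other components. The group $Q(G)$ consists of the $\Gamma$-invariant forms $q=\sum d_iq_i$ that take integer values on $Y$. We write $b_q:Y_w\to\Lambda_w$ for the polar form of $q$.

Let $L/F$ be finite separable, with absolute Galois group $\Gamma_L$. A weight $\lambda$ whose class in $\Lambda_w/\Lambda_r$ is fixed by $\Gamma_L$ has a Tits algebra $\beta_L(\lambda)\in\Br(L)$, which depends additively on that class \cite[\S27]{KMRT}. Let $\Lambda_0(L)$ be the group of such $\lambda\in\Lambda$ with $\beta_L(\lambda)=0$, and put $\Lambda_0=\Lambda_0(F)$.

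For a weight $\lambda$ put $c(\lambda)=\frac12\sum_{\nu\in W\lambda}\nu^2$. If $\lambda$ belongs to a single component $i$, define the integer $N(\lambda)$ by $c(\lambda)=N(\lambda)q_i$. In general, write $\lambda=\sum\lambda_i$ and $r_i=|W\lambda_i|$. Each orbit sums to zero, so $r_i\lambda_i\in\Lambda_r$ and
\begin{equation}\label{eq:c}
c(\lambda)=\sum_i\Big(N(\lambda_i)\prod_{j\ne i}r_j\Big)q_i .
\end{equation}
The group $\Dec(G)$ is the image of the representation ring of $G$ under the second Chern class. By Tits's description of representations (see \cite[Part 2, \S10]{GMS} and \cite[\S3c]{M1}), it is generated by the elements
\begin{equation}\label{eq:gen}
\Tr_{L/F}\big(\ind\beta_L(\lambda)\cdot c(\lambda)\big),\qquad \lambda\in\Lambda\text{ fixed by }\Gamma_L,
\end{equation}
where $\Tr_{L/F}$ is the sum over $\Gamma/\Gamma_L$.

Suppose now that $G$ is of inner type. Call a component \emph{odd} if it has type $A_{n-1}$ with $n$ even, $C_n$ with $n$ odd, or $D_n$ with $n$ odd. Put $\delta_i=n,\,2,\,4$ in these three cases. Let $\eps_i$ be the element of order 2 in the part of $\Lambda_w/\Lambda_r$ belonging to $i$. We write $\eps_i\in\Lambda$ to mean $\eps_i\in\Lambda/\Lambda_r$, and similarly for $\Lambda_0$.

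\begin{thm}\label{thm:main}
Let $G$ be a semisimple group of inner type over any field $F$. Then
\[\Invn\simeq(\hat C\otimes F^\times)\oplus Q_0(G)/\Dec(G),\]
where
\begin{align*}
Q_0(G)&=\{q\in Q(G): b_q(Y)\subset\Lambda_0\},\\
\Dec(G)&=\sum_i\Z\, n_iq_i+\sum_{\{i,j\}}\Z\,(\delta_iq_i+\delta_jq_j).
\end{align*}
Here $n_i$ is the number that Theorem \ref{thm:simple} assigns to the simple quotient of $G$ whose characters are the elements of $\Lambda$ belonging to $i$. The last sum runs over pairs of distinct odd components with $\eps_i+\eps_j\in\Lambda_0$.
\end{thm}
\begin{proof}
This follows from Theorem \ref{thm:dec}, Lemma \ref{lem:theta} and Theorem \ref{thm:semisimple}.
\end{proof}

Merkurjev relates $\theta_G^*$ to the Tits class in \cite{M2}. We prove the statement that we need directly.

\begin{lem}\label{lem:theta}
If $G$ is of inner type, then $\ker\theta_G^*=Q_0(G)/\Dec(G)$.
\end{lem}
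\begin{proof}
Let $I$ have class $q=\sum d_iq_i$. Its pullback to $\tilde G$ is $\sum d_iR_i$, where $R_i$ is the Rost invariant of the $i$-th factor. Let $y\in Y$ and choose $m$ with $my\in Y_r$. The cocharacter $my$ maps $\mu_m$ into $C$. So $(t)\in H^1(F(t),\mu_m)$ gives a $\tilde G$-torsor whose induced $G$-torsor is trivial.

Garibaldi and Merkurjev \cite[Thm.~1.2]{GM} show that on torsors coming from the center, $R_i$ is minus the cup product with the Tits class, for the pairing defined by $b_{q_i}$. The value of $\sum d_iR_i$ on our torsor is thus $\beta_F(b_q(y))\cup(t)$, up to sign. This value is zero, so $b_q(y)\in\Lambda_0$.

Conversely, let $q\in Q_0(G)$. Let $G_0$ be the split form of $G$. Let $G^\flat$ be its quotient with character lattice $\Lambda_0$ and cocharacter lattice $Y_0$. The Tits algebras of $\Lambda_0$ are split, so $G$ is the twist of $G_0$ by a $G^\flat$-torsor $\xi$. Let $G^+$ be the split group isogenous to $G_0\times G_0$ with cocharacter lattice
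\[\{(y,y')\in Y_0\times Y_0: y-y'\in Y\}.\]
It contains the normal subgroup $G_0\times1$ and a diagonal copy of $G^\flat$. The form $(q,-q)$ lies in $Q(G^+)$, because
\[q(y)-q(y')=q(y-y')+b_q(y-y')(y')\in\Z.\]

The twist of $G^+$ by $\xi$ has the same torsors as $G^+$, hence the same invariants. Its characters have split Tits algebras, so its lattice $\Dec$ is also that of $G^+$, and classes can be computed over $F_\sep$. The twist therefore has an invariant of class $(q,-q)$. Its restriction to the subgroup $G$ has class $q$.
\end{proof}

\section{Absolutely Simple Groups}

In this section $G$ is absolutely simple, of inner or outer type, and $q$ is the normalized form of its only component. Write $\Dec(G)=n_G\Z q$. By (\ref{eq:gen}), $n_G$ is the gcd of the numbers $[L:F]\ind\beta_L(\lambda)N(\lambda)$. We number the fundamental weights $\omega_l$ as in Bourbaki. In type $A_{n-1}$ with $n$ even, $\eps$ is the class of $\omega_{n/2}$. For outer types, $F'$ is the field of definition of a node moved by $\Gamma$, so $[F':F]$ is 2 or 3, and $n'=n_{G_{F'}}$.

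\begin{thm}\label{thm:simple}
The number $n_G$ is given by the following table.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l}
${}^1\!A_{n-1}$ & $2m$ if $n$ is even and $\eps\notin\Lambda$; otherwise $m$; here $m=[\Lambda_w:\Lambda_0]$\\
${}^2\!A_{n-1}$, $n\ge3$ & $\gcd\big(2n',\,2n,\,\ind\beta_F(\eps)\binom{n-2}{n/2-1}\big)$, where the last entry\\
& is present only if $n$ is even and $\eps\in\Lambda$\\
$B_n$, $n\ge3$ & $2$\\
$C_n$, $n\ge2$ & $1$ if $\omega_1\in\Lambda_0$; $4$ if $n$ is odd and $G$ is adjoint; otherwise $2$\\
${}^1\!D_4$, ${}^2\!D_4$ & $2$ if $\Lambda_0\ne\Lambda_r$; otherwise $4$\\
${}^3\!D_4$, ${}^6\!D_4$ & $3n'$\\
$D_n$, $n\ge5$ & $2$ if $\omega_1\in\Lambda_0$; $8$ if $n$ is odd and $G$ is adjoint; otherwise $4$\\
${}^1\!E_6$, ${}^2\!E_6$, $E_7$ & $6$, $12$, $12$\\
$E_8$, $F_4$, $G_2$ & $60$, $6$, $2$
\end{tabular}
\end{center}
\end{thm}

The simply connected cases are in \cite[Part 2, App.~B]{GMS}, the inner adjoint cases in \cite{M1}, and the split groups $\SL_n/\mu_{p^r}$ and $\Hsp_{4n}$ in \cite{BR}. The proof occupies the rest of the section.

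\subsection{A lower bound}
Let $m_l$ be the coefficient of $\alpha_l^\vee$ in the coroot of the highest root. Let $x_l$ be the vertex of the fundamental alcove that is a positive multiple of $\omega_l^\vee$. Then $b_q(x_l)=\omega_l/m_l$. The roots that are integral on $x_l$ form a subsystem of full rank, with Weyl group $W_l$.

\begin{lem}\label{lem:lower}
For every weight $\lambda$ we have $N(\lambda)\omega_l/m_l\in\Z\lambda+\Lambda_r$. If $\Gamma$ fixes the node $l$, then $n_G\omega_l/m_l\in\Lambda_0$.
\end{lem}
\begin{proof}
We have $N(\lambda)b_q(x_l)=\sum_{\nu\in W\lambda}\nu(x_l)\nu$. On a $W_l$-orbit $O$, the number $\nu(x_l)$ is constant modulo $\Z$, and $\sum_O\nu=0$. Hence
\begin{equation}\label{eq:orbit}
\sum_{\nu\in O}\nu(x_l)\nu\ \text{ is an integer combination of elements of }O.
\end{equation}
This gives the first claim. For the second, multiply by $[L:F]\ind\beta_L(\lambda)$ and use restriction and corestriction.
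\end{proof}

\subsection{$\Dec(G)$ for type $A$}
A root has $N=2n$, and $N(\omega_k)=\binom{n-2}{k-1}$. As in \cite[\S4.2]{BR}, Kummer's theorem gives
\begin{equation}\label{eq:kummer}
v_p\binom{n}{p^v}=v_p(n)-v\quad\text{and}\quad v_p(N(\omega_{p^v}))=v\qquad\text{for }0\le v<v_p(n).
\end{equation}
If $s=v_2(n)\geq1$, put $\lambda_\eps=(n/2^s)\omega_{2^{s-1}}$. This weight has class $\eps$, its orbit has size congruent to $2$ modulo $4$, and $v_2(N(\lambda_\eps))=s-1$.

Let $G$ be inner. Lemma \ref{lem:lower} gives $m\mid n_G$. If $n$ is even and $\eps\notin\Lambda$, then $u=[\Lambda:\Lambda_r]$ is odd and $v_2(m)=v_2(n)$. In this case $u\omega_1^\vee\in Y$ and $q(u\omega_1^\vee)=u^2(n-1)/2n$, so the inclusion $\Dec(G)\subset Q(G)$ gives $2m\mid n_G$.

For the upper bound, fix a prime $p$ and put $v=v_p(m)$. If $v<v_p(n)$, the weight $(m/p^v)\omega_{p^v}\in\Lambda_0$ shows that $v_p(n_G)\le v$. If $v=v_p(n)$, the roots show that $v_p(n_G)\le v_p(2m)$. It remains to remove the factor 2 when $n$ is odd or $\eps\in\Lambda$. In the first case use $N(m\omega_1)=m^2$. In the second use $\lambda_\eps$: its Tits algebra is the $(n/2)$-th power of an algebra of degree $n$, so it has index at most 2.

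Let $G$ be outer. The fields $L\supset F'$ contribute exactly $2n'\Z$. For any other $L$, the weight $\lambda$ is self-dual, so its class is $0$ or $\eps$.

Suppose that the class is $0$. By the case of $\PGL_n$, the number $N(\lambda)$ is divisible by $2n$ for even $n$ and by $n$ for odd $n$. It is also even. Indeed, summing over the pairs $\pm\nu$ in the orbit, we have $N(\lambda)=\sum\nu(\alpha^\vee)^2\equiv\sum\nu(\alpha^\vee)\pmod2$ for every coroot $\alpha^\vee$, and some coroot is a sum of two others. So these weights contribute $2n\Z$, with $2n$ attained by the highest root.

Suppose that the class is $\eps$. The coordinates of $\lambda$ are numbers $\pm a_j\in\frac12+\Z$, with multiplicities $h_j$ adding up to $n/2$. Put $P=(n/2)!/\prod h_j!$. Then
\begin{equation}\label{eq:selfdual}
|W\lambda|=\binom{n}{n/2}P^2,\qquad N(\lambda)=\frac{2|W\lambda|}{n-1}\sum h_ja_j^2 .
\end{equation}
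Since $n/2$ divides each $Ph_j$, the number $N(\lambda)$ is a multiple of $\binom n{n/2}\frac{n}{4(n-1)}=N(\omega_{n/2})$. Finally, $\ind\beta_F(\eps)$ divides $[L:F]\ind\beta_L(\eps)$. This proves the second row.

\subsection{$\Dec(G)$ for the other types}
In type $B_n$ we have $m_2=2$, $\omega_1\in\Lambda_r$ and $N(\omega_1)=2$. So $n_G=2$.

The weights $\omega_1,2\omega_1,\omega_2$ have $N=1,4,2(n-1)$ in type $C_n$, and $N=2,8,4(n-1)$ in type $D_n$. The last two lie in $\Lambda_r$. If $n$ is odd and $G$ is not adjoint, then $\omega_1\in\Lambda$, and its Tits algebra has degree $2n$ and exponent at most 2, hence index at most 2. This gives all the upper bounds, after renumbering in type $D_4$ if necessary.

For the lower bounds, apply Lemma \ref{lem:lower} with $l=1$ in type $C_n$. Apply it with $l=2,3$ in type $D_n$, $n\ge5$, where $m_2=m_3=2$ and $\omega_3\equiv\omega_1$ modulo $\Lambda_r$. For adjoint groups with $n$ odd, use also that $q(\omega_n^\vee)$ is $n/4$ in type $C_n$ and $n/8$ in type $D_n$.

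In type $D_4$, every $N(\lambda)$ is even since $m_2=2$. Moreover $N(\lambda)=|W\lambda|(\lambda,\lambda)/4$, where roots have square length 2, and every nonzero orbit has size divisible by 8. So $4\mid N(\lambda)$ for $\lambda\in\Lambda_r$. If $G$ is not trialitarian and $\Lambda_0=\Lambda_r$, then $[L:F]\ind\beta_L(\lambda)$ is even for $\lambda\notin\Lambda_r$. Hence $4\mid n_G$ in this case.

For the remaining types we use $n_{\tilde G}\mid n_G$ and the known values of $n_{\tilde G}$. In the trialitarian case $3\mid n_{\tilde G}$, while $n'\mid n_G\mid3n'$ and $n'$ is a power of 2. In type ${}^1\!E_6$, the roots and $3\omega_1$ have $N=24$ and $54$, so $n_G\mid6$. It follows that $n_G\mid12$ in type ${}^2\!E_6$. In type $E_7$, the roots and $2\omega_7$ have $N=36$ and $48$, so $n_G\mid 12$. These bounds equal $n_{\tilde G}$. In types $E_8,F_4,G_2$ we have $G=\tilde G$. This proves Theorem \ref{thm:simple}.\qed

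\section{Semisimple Groups}

Now let $G$ be any semisimple group. Let $F_i$ be the field of definition of the component $i$, and $F_{ij}$ that of the unordered pair $\{i,j\}$. For $L\supset F_i$, let $n_i(L)$ be the number given by Theorem \ref{thm:simple} for the absolutely simple quotient of $G_L$ whose characters are the elements of $\Lambda$ belonging to $i$. Put $n_i=n_i(F_i)$.

Call $i$ \emph{odd over $L$} if its type over $L$ is ${}^1\!A_{n-1}$ with $n$ even, ${}^2\!A_{n-1}$ with $n$ a power of 2, or $C_n$ or $D_n$ with $n$ odd. Define $\delta_i$ and $\eps_i$ as before. Call distinct components $i,j$ \emph{linked} if both are odd over $F_iF_j$ and $\eps_i+\eps_j\in\Lambda_0(F_{ij})$.

\begin{thm}\label{thm:semisimple}
For every semisimple group $G$, the lattice $\Dec(G)$ is generated by the elements $\Tr_{F_i/F}(n_iq_i)$ for all components $i$, and the elements $\Tr_{F_{ij}/F}(\delta_iq_i+\delta_jq_j)$ for all linked pairs $\{i,j\}$.
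\end{thm}

For split groups with factors of one type, generators of this shape appear in \cite{BDZ, Ba1}.

\subsection{Weights of one component}
In the next two lemmas, $L\supset F_i$, the weight $\lambda\ne0$ belongs to the component $i$ and is fixed by $\Gamma_L$, and $r=|W\lambda|$.

\begin{lem}\label{lem:key}
Let $k_0$ be the least positive integer with $k_0\lambda\in\Lambda_0(L)$. Then $n_i(L)$ divides $2k_0N(\lambda)$. It divides $k_0N(\lambda)$ unless $v_2(k_0)=v_2(r)>0$.
\end{lem}
\begin{proof}
Since $r\lambda\in\Lambda_r$, we have $k_0\mid r$. Send the $r$ standard weights of $\SL_r$ to the elements of $W\lambda$. This defines a map of weight lattices that takes roots into $\Lambda_r$ and the normalized form to $N(\lambda)q_i$. It takes each orbit sum of characters of $\SL_r/\mu_{k_0}$ to an element of $\Z[\Lambda_0(L)]$ invariant under $W$ and $\Gamma_L$. By (\ref{eq:gen}), $n_i(L)$ therefore divides $n_{\SL_r/\mu_{k_0}}N(\lambda)$. Now use the first row of Theorem \ref{thm:simple}.
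\end{proof}

\begin{lem}\label{lem:odd}
Suppose that $r$ and the order of $\lambda$ in $\Lambda_w/\Lambda_r$ have the same 2-adic valuation $a\ge1$. Then $i$ is odd over $L$, and $v_2(rN(\lambda))=v_2(\delta_i)$.

Conversely, suppose that $i$ is odd over $L$. Then $n_i(L)\mid2\delta_i$, and there is a weight $\lambda$ of class $\eps_i$, fixed by $\Gamma_L$, such that $r\equiv2\pmod4$ and $2N(\lambda)$ is an odd multiple of $\delta_i$.
\end{lem}
\begin{proof}
After multiplying $\lambda$ by an odd number, we may assume that its class has order $2^a$. Choose a coweight $y$ such that $\xi=\lambda(y)$ has denominator $2^a$. For $\nu\in W\lambda$ write $\nu(y)=\xi+z_\nu$ with $z_\nu\in\Z$. The integer $\sum z_\nu=-r\xi$ is odd, and
\[N(\lambda)q_i(y)=\tfrac12\Big(\sum z_\nu^2-r\xi^2\Big).\]
Hence $v_2(N(\lambda)q_i(y))=-a-1\le-2$.

This is impossible in type $B_n$, and in type $C_n$ with $n$ even, where $q_i(y)\in\frac12\Z$. It is also impossible in type $E_7$, and in type $D_n$ with $n$ even, where $q_i(y)\in\frac14\Z$ and $N(\lambda)$ is even by Lemma \ref{lem:lower}. The other types having a class of even order are $A_{n-1}$ with $n$ even, and $C_n$, $D_n$ with $n$ odd. There we can take $y=\omega_1^\vee,\omega_n^\vee,\omega_n^\vee$, with $q_i(y)=(n-1)/2n$, $n/4$, $n/8$. In each case $v_2(q_i(y))=-1-v_2(\delta_i)$, which gives the formula. In outer type $A$ we have $a=1$, so (\ref{eq:selfdual}) shows that $4\nmid\binom n{n/2}$. Thus $n$ is a power of 2.

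For the converse, $n_i(L)\mid 2\delta_i$ by Theorem \ref{thm:simple}. Take $\lambda=\omega_1$ in types $C$ and $D$. Take $\lambda=\lambda_\eps$ in type $A$, where $n/2$ divides $N(\lambda_\eps)$ by Lemma \ref{lem:lower}, and the quotient is odd by (\ref{eq:kummer}).
\end{proof}

\subsection{$\Dec(G)$ in general}
\begin{proof}[Proof of Theorem \ref{thm:semisimple}]
Let $D_1$ be the span of the generators of the first kind, and $D$ the span of all of them. Clearly $D_1\subset\Dec(G)$. Since $n_i$ divides $[LF_i:F_i]\,n_i(LF_i)$, summing over $\Gamma_L$-orbits of components gives the following.
\begin{itemize}
\item[$(*)$] If $\sum c_iq_i$ is fixed by $\Gamma_L$ and $n_i(LF_i)\mid c_i$ for all $i$, then its trace from $L$ to $F$ lies in $D_1$.
\end{itemize}

Let $i,j$ be linked. Choose weights $\lambda_i,\lambda_j$ over $F_iF_j$ as in the converse part of Lemma \ref{lem:odd}. If $\Gamma$ interchanges $i$ and $j$, take $\lambda_j$ to be the conjugate of $\lambda_i$. Then $\lambda_i+\lambda_j$ is fixed by $\Gamma_{F_{ij}}$ and lies in $\Lambda_0(F_{ij})$. By (\ref{eq:c}), the coefficients of $c(\lambda_i+\lambda_j)$ are odd multiples of $\delta_i$ and $\delta_j$. With $(*)$, this proves $D\subset\Dec(G)$.

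For the reverse inclusion, we localize at a prime $p$. Consider a generator (\ref{eq:gen}), and put $e=\ind\beta_L(\lambda)$. Write $e\,c(\lambda)=\sum c_iq_i$, so that
\[c_i=k_iN(\lambda_i),\qquad k_i=e\prod_{j\ne i}r_j .\]
Call $i$ \emph{good} if $c_i\in n_i(LF_i)\Z_{(p)}$. By $(*)$, the good components contribute an element of $D_1\otimes\Z_{(p)}$.

Suppose that $i$ is not good. Let $k_0$ be the order of $\lambda_i$ modulo $\Lambda_0(LF_i)$, and let $k'$ be the least common multiple of $e$ and the $r_j$ with $j\ne i$. Then $k'\lambda_i\equiv k'\lambda$ modulo $\Lambda_r$, so $k_0\mid k'\mid k_i$. By Lemma \ref{lem:key}, we must have $p=2$ and
\[v_2(k_0)=v_2(k')=v_2(k_i)=v_2(r_i)=:a>0.\]
In particular, exactly one of the numbers $e$ and $r_j$ $(j\ne i)$ is even.

Suppose that it is $e$. Then $s=\prod_{j\ne i}r_j$ is odd and $s\lambda_i\equiv s\lambda$ modulo $\Lambda_r$. So $s\lambda_i$ lies in $\Lambda$, and its Tits algebra over $LF_i$ has index dividing $e$. Thus $n_i(LF_i)$ divides $es^2N(\lambda_i)$, and $i$ is good, a contradiction.

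So $e$ is odd, and there is exactly one $j\ne i$ with $r_j$ even. It satisfies $v_2(r_j)=a$. Every component $l\ne i,j$ is good, because $k_l$ has two even factors. The group $\Gamma_L$ preserves $\{i,j\}$, so $L\supset F_{ij}$ and $LF_i=LF_j$. The odd number $s=e\prod_{l\ne i,j}r_l$ satisfies
\begin{equation}\label{eq:pair}
s(\lambda_i+\lambda_j)\in\Lambda_0(L).
\end{equation}
Hence the orders of both $\lambda_i$ and $\lambda_j$ modulo $\Lambda_0(LF_i)$ have valuation $a$. These orders divide the orders modulo $\Lambda_r$, which divide $r_i$ and $r_j$.

Lemma \ref{lem:odd} now shows that $i$ and $j$ are odd over $LF_i$, with $v_2(c_i)=v_2(\delta_i)$ and $v_2(c_j)=v_2(\delta_j)$. A suitable multiple of (\ref{eq:pair}) gives $\eps_i+\eps_j\in\Lambda_0(L)$. By $(*)$, our generator is congruent modulo $D_1\otimes\Z_{(2)}$ to
\[[L:F_{ij}]\,\Tr_{F_{ij}/F}(\delta_iq_i+\delta_jq_j).\]
If $[L:F_{ij}]$ is even, this lies in $D_1$ by $(*)$. If it is odd, then so is $[LF_i:F_iF_j]$. An extension of odd degree neither kills a Brauer class of order 2 nor changes outer type $A$ into inner type. So $i$ and $j$ are linked, and the element lies in $D$.
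\end{proof}

\subsection{Examples}
Let $G=\SL_1(A)/\mu_m$, where $A$ has degree $n$ and $m\mid n$. Put $m'=\lcm(m,\exp A)$. The group $\pi$ is generated by $y=(n/m)\omega_1^\vee$, with $q(y)=n(n-1)/2m^2$ and $b_q(y)=(n/m)\omega_1$. Let $\ell$ be the least common multiple of the denominator of $q(y)$ and $m'/\gcd(m',n/m)$. Then
\[\Invn\simeq F^\times/F^{\times m}\oplus\ell\Z/n_G\Z,\]
where $n_G=2m'$ if $n$ is even and $n/m$ is odd, and $n_G=m'$ otherwise. For split $A$ and $m=p^r$, the second summand is the group found in \cite[Thm.~4.1]{BR}.

Let $G$ be an inner form of $\Hsp_{4n}$, $n\ge3$. Then $n_G=4$, and a generator $y$ of $\pi$ has $q(y)\equiv n/4$ modulo $\Z$. So $\Invn$ is the sum of $F^\times/F^{\times2}$ and a cyclic group. The latter is trivial for odd $n$. It has order 4 if $4\mid n$ and the Tits algebra of the half-spin representation of $G$ is split. It has order 2 in all other cases.

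Let $G$ be absolutely simple, adjoint and of outer type. Then $Q(G)/\Dec(G)$ is $\Z/2$ for ${}^2\!A_{n-1}$ with $n$ odd and for ${}^2\!D_n$ with $4\mid n$. It is $\Z/6$ for trialitarian $D_4$, it is $\Z/4$ for ${}^2\!E_6$, and it is zero otherwise. In the nonzero cases, $H^2(F,\hat C(1))$ injects under restriction to $F'$: either $[F':F]$ is prime to $|\hat C|$, or $\hat C$ is induced from $F'$. After at most two such restrictions $G$ becomes inner, and then $\theta^*_G=0$ by Lemma \ref{lem:theta}. So $\Invi=Q(G)/\Dec(G)$.

\section{Unramified Invariants}

A class in $H^3(K)$ is \emph{unramified} if it comes from $H^3(R,\Q/\Z(2))$ for every discrete valuation ring $R\supset F$ with fraction field $K$. An invariant is unramified if all its values are. Evaluation on the generic torsor identifies the unramified invariants of $G$ with $H^3_{\mathrm{nr}}(F(BG))$, and the group $H^3_{\mathrm{nr}}$ is unchanged by purely transcendental extensions; see \cite[\S5]{BM} and \cite[\S4]{M3}.

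\begin{thm}\label{thm:nr}
Let $G$ be a split reductive group over any field $F$. Then every normalized unramified degree 3 invariant of $G$ is zero. Equivalently,
\[H^3_{\mathrm{nr}}(F(BG))=H^3(F).\]
\end{thm}

If $H$ is normal in $H_1$ and $H_1/H$ is a split torus, then $BH\to BH_1$ is a torsor under that torus. So $H$ and $H_1$ have the same unramified invariants. We may therefore assume that $G$ is semisimple.

Let $I$ be normalized and unramified, of class $q=\sum d_iq_i$. By Proposition \ref{prop:inj}, it suffices to show that $q\in\Dec(G)$. We assume the contrary and derive a contradiction.

\subsection{Restriction to subgroups of maximal rank}
The next lemma applies Merkurjev's method of reductive envelopes \cite{M3} to subgroups of maximal rank. Such subgroups are also used in \cite{Ba2}.

\begin{lem}\label{lem:res}
For every node $l$ of a component $i$, we have $d_i\omega_l/m_l\in\Lambda$.
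\end{lem}
\begin{proof}
Put $x=x_l$, with coordinate $0$ in the other components. Let $H\subset G$ be the split semisimple subgroup of maximal rank whose roots are those integral on $x$. Choose $m$ with $mx\in Y$. Let $H_1=(H\times\Gm)/\mu_m$ be the reductive group with cocharacter lattice
\[Y_1=(Y\oplus\Z)+\Z(x,1/m).\]
Then $H_1/H\simeq\Gm$, so the restriction of $I$ to $H$ extends to $H_1$.

The class map extends functorially to split reductive groups \cite{LM}. Hence $q$ is congruent modulo $\Dec(H)$ to the restriction of an integral form $q'$ on $Y_1$ that is invariant under the Weyl group of $H$. Invariance forces $(0,1)$ to be orthogonal to $Y$. So for $y\in Y$,
\[b_{q'}(x,0)(y,0)=b_{q'}(x,1/m)(y,0)\in\Z.\]
By (\ref{eq:orbit}), the polar forms of elements of $\Dec(H)$ also send $x$ into $\Lambda$. Thus $d_i\omega_l/m_l=b_q(x)\in\Lambda$.
\end{proof}

Compare this with Theorem \ref{thm:simple}. In the exceptional types $n_i$ is the least common multiple of the $m_l$, and in the classical types we use the same nodes as in the proof of that theorem. We find that $n_i\mid d_i$, except in two cases, in which we only get $n_i\mid 2d_i$:
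\begin{enumerate}
\item $i$ is odd and $\eps_i\notin\Lambda$; here $\delta_i$ is an odd multiple of $n_i/2$;
\item $i$ has type $D_4$, and its weights in $\Lambda$ all lie in $\Lambda_r$; here $n_i=4$.
\end{enumerate}
Two components of the first kind are linked if their $\eps_i$ have the same image in $\hat C$. So after subtracting an element of $\Dec(G)$, we have
\[q=\sum_{i\in A}\delta_iq_i+\sum_{j\in B}2q_j .\]
Here $B$ consists of components of the second kind, the $\eps_i$ with $i\in A$ are distinct and nonzero in $\hat C$, and $A\cup B\neq\emptyset$.

\subsection{Reduction to components of type $A_1$}
We change the group twice. Both steps pull $I$ back along a homomorphism, so $I$ stays unramified.

First, restrict to the subgroup of maximal rank in which each $j\in B$ is replaced by its subsystem $A_1^4$. The lattice $\Lambda$ is unchanged, and $2q_j$ becomes the sum of the four new forms $2q_{j'}$. The four new fundamental weights are $(e_1\pm e_2)/2$ and $(e_3\pm e_4)/2$. None of them is a weight of $D_4$. The difference of any two is a weight of $D_4$ outside its root lattice, hence outside $\Lambda$. So in the new group $\hat C$ they are nonzero, and distinct from each other and from the classes belonging to other components. Thus we may assume that $B=\emptyset$.

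Second, embed $C$ in $\tilde G\times\prod_{i\in A}\SL_2$ by $c\mapsto(c,(\eps_i(c)))$. The quotient maps onto $G$ and has the same group $C$. The new component $i'$ of type $A_1$ is linked to $i$. By Theorem \ref{thm:semisimple}, the pullback of $I$ has class $\sum2q_{i'}$.

Theorem \ref{thm:nr} now follows from the next proposition.

\subsection{A ramified value}
For groups all of whose components have type $A_1$, in characteristic $0$, the following statement is due to Merkurjev \cite{MA}, and we use his description of the invariant by norm forms. The torsors of \S\ref{sec:torsors} let us handle arbitrary further components and any field.

\begin{prop}
Let $G$ be split semisimple. Let $A$ be a nonempty set of components of type $A_1$ such that the $\eps_i$, $i\in A$, are distinct and nonzero in $\hat C$. Then no invariant $I$ of class $q=\sum_{i\in A}2q_i$ is unramified.
\end{prop}
\begin{proof}
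We have $2q_i(y)\equiv\eps_i(y)$ modulo $\Z$ for every coweight $y$. As $q$ is integral on $Y$, it follows that $\sum\eps_i=0$ in $\hat C$. In particular $|A|\ge3$.

A $G$-torsor $E$ gives quaternion algebras with Brauer classes $\eps_i(\partial E)$, whose sum is zero. The sum $\varphi(E)$ of their norm forms therefore lies in $I^3_q$. Let $J(E)=e_3(\varphi(E))$ be its Arason invariant; see \cite[\S16]{EKM} for all characteristics.

The conjugation action on $2\times2$ matrices gives $G\to\prod_A\PGL_2\to\SO_{4|A|}$. This map lifts to $\Spin_{4|A|}$ because $\sum\eps_i=0$. The Arason invariant is the only nonzero normalized invariant of $\Spin_{4|A|}$, so its class is the normalized form. That form takes the value 2 on the image of each coroot $\alpha_i^\vee$. Hence $J$ has class $q$, and $I=J+\sigma(x)$ for some $x\in\hat C\otimes F^\times$.

Fix $o\in A$, and let $\pi_0\subset\pi$ be the kernel of $\eps_o$. Every $\eps_i$ with $i\ne o$ is nontrivial on $\pi_0$. Let $\Omega_0\subset\Omega$ correspond to $\pi_0$, and let $x_0$ be the barycenter of the $\Omega_0$-orbit of the origin. Let $\Pi$ be the stabilizer of $x_0$ in the preimage of $\pi_0$ in $Y\rtimes W$. This finite group has two properties.

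First, $x_0$ is its only fixed point. Indeed, $\Pi$ contains the reflections in the walls through $x_0$, so in each component a fixed point lies in the span of the face of the alcove containing $x_0$. The subgroup $\Omega_0\subset\Pi$ permutes the vertices of that face transitively.

Second, for $i\in A\setminus\{o\}$, the $i$-th coordinate of $x_0$ is the midpoint of the alcove. So $\Pi$ acts on the root $\alpha_i$ through the character $\eps_i$.

Choose a field $k\supset F$ and a surjection $z:\Gal(k_\sep/k)\to\Pi$. Let $S$, $a$ and $E_0=E_z$ be as in \S\ref{sec:torsors}, and put $a_i=\eps_i(a)\in H^1(k,\Z/2)$. Then $a_o=0$. By the first property, $\tilde S$ is anisotropic, so $\eps_o$ does not extend to a character of $\tilde S$ over $k$. The extension of $S$ by $\Gm$ obtained from $\tilde S$ and $\eps_o$ is thus nonsplit. By Lemma \ref{lem:generic}, after replacing $k$ by a regular extension, there is $E\in H^1(k,S)$ such that the classes $b_i=\eps_i(\partial E)\in\Br(k)$ satisfy $b_o\ne0$.

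For $i\ne o$, let $k_i$ be the quadratic extension given by $a_i$, with norm form $\rho_i$. By the second property, $k_i$ splits the image of $S$ in the $i$-th copy of $\PGL_2$. So $b_i=a_i\cup(u_i)$ for some $u_i\in k^\times$.

Put $E_1=E_0+E\in H^1(k(t),S)$. By (\ref{eq:dE}), for $i\ne o$ the quaternion algebras of $E_0$ and $E_1$ are $a_i\cup(t)$ and $a_i\cup(tu_i)$. For $i=o$ they are the split algebra and $b_o$. Write $\pf{c}=\langle1,-c\rangle$, let $\rho_o$ be the norm form of $b_o$, and put
\[\psi=\sum_{i\ne o}\pf{u_i}\otimes\rho_i\in I_q^2(k).\]
The Clifford invariant of $\psi$ is $\sum_{i\ne o}b_i=b_o$, so $\rho_o+\psi\in I^3_q(k)$. In the Witt group of $k(t)$,
\[\varphi(E_1)-\varphi(E_0)=\rho_o+\langle t\rangle\otimes\psi=(\rho_o+\psi)-\pf{t}\otimes\psi .\]
Therefore
\[I(E_1)-I(E_0)=e_3(\rho_o+\psi)+x\cup\partial E+b_o\cup(t).\]
The first two terms come from $H^3(k)$, so the residue is $b_o\neq0$. One of $I(E_0)$ and $I(E_1)$ is thus ramified.
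\end{proof}

\begin{rmk}
Theorem \ref{thm:nr} does not extend to nonsplit groups: some simply connected groups have nonzero normalized unramified invariants \cite{M0,Ga}. For split groups it shows that degree 3 unramified cohomology cannot obstruct the stable rationality of $BG$. It does not decide whether $BG$ is stably rational.
\end{rmk}

\end{document}
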